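\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Rk}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathrm G_2}
\newcommand{\SLC}{\mathrm{SL}(3;\mathbb C)}
\newcommand{\dd}{\mathrm d}
\newcommand{\w}{\wedge}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\CL}{\mathcal Cl}
\newcommand{\ot}{\phi_{\mathrm{ot}}}
\DeclareMathOperator{\supp}{supp}

\title{The relative $h$-principle for closed $\G$ 3-forms with one singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

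\begin{abstract}
Closed $\G$ 3-forms are shown to satisfy the relative, parametric $h$-principle on every closed 7-manifold and in every cohomology class, including zero, once a single singular point of a fixed self-similar type is allowed. In particular, $S^7$ carries a smooth exact 3-form which is of $\G$-type away from one zero. For forms twisted by a non-trivial flat line bundle no singular point is needed for existence: every non-exact closed 1-form on a closed spin 7-manifold is the Lee form of a locally conformally closed $\G$-structure. The non-singular, untwisted extension problem is reduced to one explicit problem on the 7-ball. The proofs rest on a comparison principle for thin tubes around coassociative submanifolds, which leads to a notion of overtwistedness in $\G$ geometry.
\end{abstract}
\maketitle

\section{Introduction}

Consider stable forms of degree and codegree at least 2 in dimensions 6 and 7. For most such classes, the closed forms satisfy the relative $h$-principle. This is due to McDuff \cite{McD} for 2-forms in odd dimensions, to Crowley--Nordstr\"om \cite{CN} for $\G$ 4-forms, to Donaldson \cite{D2} for $\SLC$ 3-forms, and to Mayther \cite{M1,M2} in the other cases. There are two exceptions. One is symplectic forms, for which the $h$-principle fails. The other is $\G$ 3-forms, which are the starting point of the known constructions of compact manifolds with holonomy $\G$. Gromov's theory \cite{Gr} provides closed $\G$ 3-forms on open spin 7-manifolds, but gives no control at infinity and does not solve compactly supported extension problems. On closed manifolds the existence problem is poorly understood, and the case of $S^7$ is a well-known open question; see \cite{FF}. This paper proves the full $h$-principle for closed $\G$ 3-forms at the cost of one singular point, whose model is fixed once and for all.

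Write $(t,x)$ for the coordinates on $\R^7=\R^3\times\R^4$, where $x=(x_0,x')$ and $x'\in\R^3$, and set:
\[
\phi_0=\sum_{i=1}^3\dd t^i\w\omega_i-\dd t^{123},\qquad
\omega_1=\dd x^{01}+\dd x^{23},\quad \omega_2=\dd x^{02}+\dd x^{31},\quad \omega_3=\dd x^{03}+\dd x^{12}.
\]
A $\G$ 3-form on an oriented 7-manifold is a 3-form modelled at each point on $\phi_0$, compatibly with orientations. Such forms exist precisely on spin manifolds. Call a 3-form on $\R^7\setminus0$ \emph{self-similar} if its coefficients are invariant under dilation by $2$. A closed self-similar $\G$ 3-form is bounded, is closed as a current across the origin, and induces a metric uniformly equivalent to the Euclidean one.

Let $\phi_*$ be such a form. Let $M$ be a closed, connected, oriented 7-manifold with an oriented chart centred at a point $p$, and let $\alpha\in H^3_{\mathrm{dR}}(M)=H^3_{\mathrm{dR}}(M\setminus p)$. Let $A\subset M\setminus p$ be a compact polyhedron with connected complement, and let $\phi_A$ be a closed $\G$ 3-form near $A$ which represents the restriction of $\alpha$. Write $\Omega^3_*(M;\phi_A)$ for the space of $\G$ 3-forms on $M\setminus p$ which equal $\phi_*$ near $p$ and $\phi_A$ near $A$; in a compact family, these neighbourhoods are required to be uniform. Write $\CL^3_*(M;\phi_A)$ for the subspace of closed forms and $\CL^3_*(\alpha;\phi_A)$ for the subspace of those which represent $\alpha$.

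\begin{Thm}\label{main}
There is a closed self-similar $\G$ 3-form $\phi_*$ on $\R^7\setminus0$, homotopic to $\phi_0$ through $\G$ 3-forms, such that for all $M$, $A$, $\alpha$ and $\phi_A$ as above, the inclusions:
\[
\CL^3_*(\alpha;\phi_A)\hookrightarrow\CL^3_*(M;\phi_A)\hookrightarrow\Omega^3_*(M;\phi_A)
\]
are weak homotopy equivalences.
\end{Thm}

These forms have finite volume, so the Hitchin functional is defined on them. Taking $A=\emptyset$ gives the following application.

\begin{Cor}\label{cor}
Let $M$ be a closed, connected, spin 7-manifold. For every $\alpha\in H^3_{\mathrm{dR}}(M)$, the space $\CL^3_*(\alpha)$ is non-empty and the Hitchin functional on it is unbounded above. Moreover, $\alpha$ has a smooth representative which vanishes at one point and is a $\G$ 3-form everywhere else. In particular, this holds for $M=S^7$ and $\alpha=0$.
\end{Cor}

The singular point is needed only as a source of arbitrarily small scales, and the holonomy of a flat line bundle can play the same role. A $\G$ 3-form is \emph{locally conformally closed}, with Lee form $\theta$, if $\dd\phi=\theta\w\phi$ for a closed 1-form $\theta$; see \cite{FFR}.

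\begin{Thm}\label{lcc}
Let $M$ be a closed, connected, oriented 7-manifold and let $\theta$ be a closed, non-exact 1-form on $M$. Then every $\G$ 3-form on $M$ is homotopic to a smooth $\G$ 3-form $\phi$ with $\dd\phi=\theta\w\phi$. The class of $\phi$ in the cohomology of $\dd-\theta\w$ can be prescribed arbitrarily.
\end{Thm}

This paper does not decide whether the singular point in Theorem \ref{main} can be removed. It does reduce the existence part of that question to a single example, the explicit form $\ot$ of eqn.\ \eqref{model}, which is defined outside a 7-ball $K\subset\R^7$.

\begin{Thm}\label{crit}
The following are equivalent.
\begin{enumerate}
\item Some closed $\G$ 3-form on $\R^7$ agrees with $\ot$ outside $K$.
\item On every connected, oriented 7-manifold, a $\G$ 3-form which agrees with a closed form $a$ outside a compact set is homotopic, with compact support, to a $\G$ 3-form $a+\dd\beta$ with $\beta$ compactly supported.
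\end{enumerate}
\end{Thm}

The relation defining closed $\G$ 3-forms meets every principal subspace in a proper convex set. Thus neither ampleness nor the avoidance method of \cite{M2} applies to it. Convex integration is used here only to reach a closed form which fails to be of $\G$-type on finitely many boxes. Each box is fibred by 4-discs on which the form vanishes, and all that is lacking is flux across the fibres (\S\ref{defects}). The missing flux is supplied by \emph{slots}, which are thin tubes around coassociative submanifolds whose own flux is negative. The key result, Lemma \ref{compare}, allows a slot to be stretched to a great length while becoming only slightly thicker. A single slot of small enough flux (\S\ref{overtwisted}) can therefore be wound through every box many times (\S\ref{removing}).

The idea of prescribing one overtwisted piece and using it to absorb all defects is due to Borman--Eliashberg--Murphy \cite{BEM}. Theorem \ref{main} is modelled on the results of Eliashberg--Murphy \cite{EMu} for symplectic forms with a conical point, and Theorem \ref{lcc} on the existence theorems for conformal symplectic structures in \cite{EMu,BM}. Those results rest on contact topology, which is not used here. The forms on bundles of self-dual 2-forms go back to Bryant--Salamon \cite{BS}, and the degenerate linear algebra of Lemma \ref{adiabatic} is close to that of Donaldson's adiabatic limit \cite{D1}.

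\section{Preliminaries}

\subsection{$\G$ 3-forms}\label{linear}

Two standard facts will be used; see \cite[\S2.1]{D2} and \cite[Ch.\ IV]{HL}.

\begin{enumerate}
\item[(G1)] A form $\rho+\dd u\w\omega$ on $\R\oplus\R^6$ is a $\G$ 3-form if and only if $\rho$ is an $\SLC$ 3-form and $\omega$ tames the complex structure $J_\rho$, the sign of $J_\rho$ being fixed by the orientation. For fixed $\rho$, this is a convex condition on $\omega$.
\item[(G2)] A 4-plane on which a $\G$ 3-form vanishes is called coassociative. Every such pair is linearly equivalent to $(\phi_0,\{t=0\})$, with stabiliser $\mathrm{SO}(4)$. Hence coassociative planes are oriented, and the oriented orthonormal frames of coassociative planes with a given first vector form a copy of $\mathrm{SU}(3)$.
\end{enumerate}

The form $\sum\dd t^i\w\omega_i-\lambda\,\dd t^{123}$ is a $\G$ 3-form exactly when $\lambda>0$. Hence, if $\phi$ vanishes on $\{t=0\}$, the set of $\lambda$ for which $\phi-\lambda\,\dd t^{123}$ is a $\G$ 3-form is either empty or an open half-line.

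Let $H\subset\R^7$ be a 3-plane. Call a 3-form $\psi$ \emph{adapted} to $H$ if $\psi(y,y',\cdot)=0$ for all $y,y'\in H$ and the quadratic form $y\mapsto(y\hk\psi)^2\in\bigwedge^4(\R^7/H)^*$ on $H$ is definite.

\begin{Lem}\label{adiabatic}
An adapted form $\psi$ determines orientations of $H$ and $\R^7$ with the following property. There is $\epsilon>0$ such that $\psi-\mu$ is a $\G$ 3-form whenever $|\mu|^2<\epsilon\,\mu(H)$, where $\mu(H)$ is the value of $\mu$ on an oriented orthonormal basis of $H$. The constant $\epsilon$ is uniform on compact sets of adapted forms.
\end{Lem}

\begin{proof}
A definite 3-plane of 2-forms on $\R^4$ is the space of self-dual forms of a conformal structure. Hence there are linear coordinates in which $H=\{x=0\}$ and $\psi=\sum\dd t^i\w\omega_i+\gamma$, where $\gamma$ is a 3-form in $x$. Write $\gamma=\xi\w\omega_1$ and absorb $\xi$ into $\dd t^1$. Orient $H$ by $\dd t^{123}$.

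Decompose $\mu=\lambda\,\dd t^{123}+\mu_{2,1}+\mu_{1,2}+\mu_{0,3}$ according to its degrees in $t$ and $x$. Substituting $\lambda^{-1/2}t$ for $t$ and multiplying by $\lambda^{1/2}$ turns $\psi-\mu$ into:
\[
\phi_0-\lambda^{-1/2}\mu_{2,1}-\mu_{1,2}-\lambda^{1/2}\mu_{0,3}=\phi_0+O(\epsilon^{1/2}).\qedhere
\]
\end{proof}

\subsection{Tubes around coassociative submanifolds}\label{tubes}

Let $(X,h)$ be an oriented Riemannian 4-manifold and let $\Lambda^+_h$ be its bundle of self-dual 2-forms, normed by $t\w t=2|t|^2\mathrm{vol}_h$. Let $\Theta$ be the tautological 2-form on $\Lambda^+_h$. On the unit sphere bundle, let $v$ be the Euler form of the vertical tangent bundle defined by the Levi-Civita connection, normalised to restrict to the area form on each fibre. Regard $v$ as a closed form on the complement of the zero section. Then $|t|^3v$ is smooth, so:
\[
\phi_h=\dd\Theta-\dd\left(\tfrac13|t|^3\right)\w v
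\]
is a smooth closed form. It is modelled on $\phi_0$ along the zero section, and it equals $\phi_0$ when $h$ is Euclidean.

Suppose that $X$ is coassociative for a $\G$ 3-form $\psi$, with induced metric $h$. By (G2), the map $y\mapsto(y\hk\psi)|_X$ identifies the normal bundle with $\Lambda^+_h$. In a corresponding tubular neighbourhood, $\psi=\phi_h$ at all points of $X$.

\subsection{Extension problems}

Let $M$ be a connected, oriented 7-manifold, not necessarily compact, and let $L$ be an oriented flat real line bundle over $M$. All forms on $M$ below take values in $L$. The $\G$ condition makes sense for such forms, because it is invariant under positive scalars. Let $D^q$ be the $q$-disc, $q\ge0$.

\begin{Defn}
An \emph{extension problem} consists of smooth families $(a_z)$ of closed 3-forms and $(F_z)$ of $\G$ 3-forms, $z\in D^q$, which agree outside a compact subset of $\operatorname{int}D^q\times M$. A \emph{solution} is a family of $\G$ 3-forms $a_z+\dd\beta_z$ which is homotopic to $F$ through families of $\G$ 3-forms, where both $\beta$ and the homotopy have compact support in $\operatorname{int}D^q\times M$.
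\end{Defn}

Since the $\G$ condition is open, families which are only continuous in $z$ can always be smoothed.

\section{Reducing to fibred defects}\label{defects}

\begin{Defn}
A family $(\phi_z)$ of closed 3-forms has \emph{fibred defects} if there are finitely many pairs $(Z_j,U_j)$, where $Z_j\subset\operatorname{int}D^q$ is a closed cube and $U_j=\{|t|\le1,|x|\le1\}$ is a box embedded in $M$, such that:
\begin{enumerate}
\item for each $j$, the boxes $U_i$ with $Z_i\cap Z_j\ne\emptyset$ are pairwise disjoint;
\item $\phi$ is a $\G$ 3-form outside $\bigcup Z_j^\circ\times U_j^\circ$, where $Z_j^\circ$ is a smaller concentric open cube and $U_j^\circ=\{|t|<\frac14,|x|<\frac14\}$;
\item for $z\in Z_j$, the form $\phi_z$ vanishes on the fibres $t=\mathrm{const}$ of $U_j$, and $\phi_z-\lambda\,\dd t^{123}$ is a $\G$ 3-form on $U_j$ for all large $\lambda$.
\end{enumerate}
Subtracting $\lambda\,\dd t^{123}$ on each $Z_j\times U_j$, where the function $\lambda\ge0$ vanishes near the boundary and is large on $Z_j^\circ\times U_j^\circ$, gives a family of non-closed $\G$ 3-forms. Call this the \emph{regularisation} of $\phi$.
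\end{Defn}

\begin{Prop}\label{reduce}
Let $(a,F)$ be an extension problem with $F=a$ near $D^q\times E$, where $E\subset M$ is closed. Then there is a family $\phi=a+\dd\beta$ with fibred defects whose regularisation is homotopic to $F$. The defects, the support of $\beta$ and the support of the homotopy lie in a compact subset of $\operatorname{int}D^q\times(M\setminus E)$.
\end{Prop}

\begin{proof}
All changes below are supported in such a compact set.

\emph{Step 1: the level sets of a function.} Choose a Morse function $u$ on $M$. Adding an exact form to $a$, arrange that $a=F$ at the critical points of $u$. After a small homotopy of $F$, they agree near these points.

Consider the condition on $\beta$ that $a+\dd\beta$ restrict to an $\SLC$ 3-form on the regular part of each level set of $u$. This relation is open and ample (cf.\ \cite[\S7]{M1}). Indeed, fix the restriction of a 3-form on $\R^6$ to a hyperplane $\ker\xi'$. There is no $\SLC$ extension unless this restriction is equivalent to $\xi\w\omega_1$ on $\R\oplus\R^4$. In that case, $\xi\w\omega_1+\xi'\w\omega'$ is an $\SLC$ 3-form exactly when $\omega'|_{\R^4}$ projects to a positive vector of $\omega_1^\perp\cong\R^{2,3}$. The positive vectors form a connected set whose convex hull is $\R^{2,3}$.

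Open ample relations satisfy the relative parametric $h$-principle \cite[Ch.\ 18]{EMi}. Hence there is a family $\phi=a+\dd\beta$ whose restriction $\rho$ to the level sets is of $\SLC$-type and is homotopic to that of $F$. Using a gradient-like vector field, write $\phi=\rho+\dd u\w\omega$ away from the critical points. The remaining steps change $\rho$ by a $C^0$-small amount, and the regularisation will not change it at all. By the convexity in (G1), the regularisation will therefore be homotopic to $F$.

\emph{Step 2: one direction at a time.} Call a 2-form \emph{simple} if it equals $\frac i2\xi\w\bar\xi$ for a non-zero $(1,0)$-form $\xi$ of $J_\rho$. Choose finitely many simple forms $\sigma_k$, each defined on a chart of $D^q\times M$, and functions $f_k\ge0$ compactly supported in these charts, such that $\omega+\sum f_k\sigma_k$ tames $J_\rho$. Choose 1-periodic functions $\kappa_k\ge0$ of mean $1$ with disjoint supports, and periodic functions $p_k$ with $p_k'=1-\kappa_k$. Replace $\phi$ by:
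\[
\phi+\sum_k\dd\big(\nu\,p_k(u/\nu)f_k\sigma_k\big)=\phi+\sum_k\big(1-\kappa_k(u/\nu)\big)f_k\,\dd u\w\sigma_k+O(\nu),
\]
with $\nu>0$ small. The new form is of $\G$-type outside the supports of the functions $\kappa_k(u/\nu)f_k$. These supports lie over disjoint sets of values of $u$, so they can be treated separately. Near the $k$th support, taming is restored by adding a multiple of a form which is close to $\sigma_k$ and simple for the new $\rho$.

It therefore suffices to treat the case where $\omega+f\sigma$ tames $J_\rho$, for one simple form $\sigma$ and one function $f\ge0$ supported in a chart with coordinates $(z,u,y)$.

\emph{Step 3: straightening the fibres.} For small $r>0$, write $f=\sum_jf_j$, where $f_j\ge0$ is supported in a cube $Q_j$ of side $r$, its derivatives of order $i$ are $O(r^{-i})$, and the cubes have bounded overlap. Let $\sigma_j=\dd y_j'\w\dd y_j''$ be the constant form which agrees with $\sigma$ at the centre of $Q_j$. Colour the cubes, with a number of colours independent of $r$, so that cubes of the same colour are separated by a large fixed multiple of $r$. Choose $\kappa_j$ and $p_j$ as in Step 2, depending only on the colour of $Q_j$. With $\nu=r^{3/2}$, set:
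\[
\phi'=\phi+\sum_j\dd\big(\nu\,p_j(u/\nu)f_j\sigma_j\big)=\phi+\sum_j\big(1-\kappa_j(u/\nu)\big)f_j\,\dd u\w\sigma_j+O(r^{1/2}).
\]

Work within distance $O(r)$ of $Q_j$ and consider the fibres of $t=(-u,y_j',y_j'')$. At the centre of $Q_j$ the fibre is complex, so $\rho$ vanishes on it. For neighbouring cubes, $\sigma_i$ restricts to $O(r)$ on the fibres. Hence the restriction of $\phi'$ to the fibres is $O(r)$, and its first derivatives in $(u,y)$ are $O(1)$. Its fibrewise radial primitive $\gamma_j$ satisfies $\gamma_j=O(r^2)$ and $\dd\gamma_j=O(r)$.

Let $\zeta_j$ be a cut-off at scale $r$ which equals $1$ on a fixed enlargement of $Q_j$. Let $\tilde\kappa_j$ be a periodic cut-off which equals $1$ near $\supp\kappa_j$, with disjoint supports for different colours. Set:
\[
\phi''=\phi'-\sum_j\dd\big(\tilde\kappa_j(u/\nu)\,\zeta_j\gamma_j\big)=\phi'+O(r^{1/2}).
\]
The summands have disjoint supports, so $\phi''$ vanishes on the fibres wherever $\tilde\kappa_j\zeta_j=1$. For small $r$, the form $\phi''+\sum\kappa_jf_j\,\dd u\w\sigma_j$ is of $\G$-type, being close to $\phi+f\,\dd u\w\sigma$.

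For each $j$ and each period of $u/\nu$, enclose the corresponding part of $\supp(\kappa_jf_j)$ in the interior of a product of a parameter cube, a 3-ball in $t$ and a 4-ball in the fibre, on which $\tilde\kappa_j\zeta_j=1$. Since $\dd u\w\sigma_j=-\dd t^{123}$, conditions (2) and (3) hold after reparametrising the two balls. Condition (1) follows from the separation of cubes of the same colour.
\end{proof}

\section{Slots}\label{slots}

From now on $\delta>0$ is a small parameter. An object on a subset of $\R^4$ is called \emph{bounded} if each of its derivatives is bounded independently of $\delta$ and of any auxiliary parameters. For metrics, embeddings and positive scale factors, the same is required of the inverse. A \emph{thickness} is a positive function $r$ such that the scale factor $r/\bar r$ is bounded, for some constant $\bar r\in[\delta^{0.41},\delta^{0.35}]$. Put $r_*=\delta^{0.34}$. The exponents are chosen so that:
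\[
\delta^{1/2}\ll\bar r\ll r_*\ll\delta^{1/3}\qquad\text{and}\qquad\bar r^3\ll\delta^{1.01}.
\]
All statements hold once $\delta$ is small enough in terms of the bounds.

\subsection{Changing the metric}

\begin{Defn}
Let $X\subset\R^4$ be a domain with a bounded metric $h$. Let $B\subset X$ be closed, let $m$ be a bounded function supported in $B$ and let $r$ be a thickness. A \emph{slot} with data $(h,B,m,r)$ is a closed $\G$ 3-form on the tube $\{|t|\le4r_*\}\subset\Lambda^+_h$ which equals:
\begin{equation}\label{outer}
\phi_h-\delta\,\dd m\w v
\end{equation}
outside the \emph{inner part} $\{x\in B,\ |t|\le r(x)\}$. Call $B$ the \emph{base} and $m$ the \emph{profile}.
\end{Defn}

The second term in eqn.\ \eqref{outer} is $O(\delta/|t|^2)$, so this form is automatically of $\G$-type outside the inner part. If $X$ is connected and $B\neq X$, Stokes' theorem shows that the inner part adds a flux $4\pi\delta m(x)$ to the normal disc over $x$. The slots of interest are those for which $m$ is somewhere negative.

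\begin{Lem}\label{compare}
Let a slot with data $(h_0,B,m_0,r_0)$ be given. Let $h_1$ be a bounded metric, let $m_1\ge m_0$ be a bounded function and let $r_1$ be a thickness with the same constant $\bar r$ as $r_0$. Suppose that, within some fixed distance of $B$:
\[
r_1h_1\ge4r_0h_0,\qquad\text{and}\qquad m_1\ge m_0+\delta^{0.01}\ \text{ wherever }h_1\ne h_0.
\]
Then there is a slot with data $(h_1,B\cup\supp m_1,m_1,r_1)$. It depends continuously on the given slot and on the data. It equals the given slot over any open set on which $h_1=h_0$ and $m_1=m_0$.
\end{Lem}

\begin{proof}
Away from $B$ the given slot is $\phi_{h_0}$, so $h_0$ and $r_0$ may be altered freely there. Using a bounded cut-off, interpolate $r_0h_0$ to $\frac14r_1h_1$ and $r_0$ to $\frac14r_1$. The two hypotheses then hold on all of $X$.

Choose non-decreasing functions $\chi_1,\chi_2:\R\to[0,1]$ which equal $0$ for $u\le\frac18$ and $1$ for $u\ge\frac54$, with $\chi_2'>0$ on $\supp\chi_1'$. On $X\times\R$ define:
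\begin{gather*}
g_u=e^u\left((1-\chi_1)r_0h_0+\tfrac14\chi_1r_1h_1\right),\qquad
\varrho=e^u\left((1-\chi_1)r_0+\tfrac14\chi_1r_1\right),\\
P=\tfrac13\varrho^3+\delta m_0+\delta\chi_2\,(m_1-m_0).
\end{gather*}
The first hypothesis gives $\partial_ug_u\ge g_u$. Let $T$ be the 7-manifold of pairs $(u,\omega)$ with $\omega\in\Lambda^+_{g_u}$ and $\omega^2=2\mathrm{vol}_{g_u}$. It is a 2-sphere bundle over $X\times\R$ and carries a tautological 2-form $\Theta$. Let $v$ be its normalised Euler form, for the connection given by the Levi-Civita connections of $h^u=g_u/\varrho$ and by $\nabla_u=\partial_u+\frac12(h^u)^{-1}\partial_uh^u$. Consider the closed form:
\begin{equation}\label{shell}
\dd\Theta-\dd P\w v.
\end{equation}
For $u\le\frac18$, $T$ is an open subset of $\Lambda^+_{h_0}$ on which $|t|=e^ur_0$, and \eqref{shell} is the form \eqref{outer} for the old data. For $u\ge\frac54$, it is the form \eqref{outer} for the new data, with $|t|=\frac14e^ur_1$. Note that $\frac54<\log4$.

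It remains to check that \eqref{shell} is of $\G$-type for $0\le u\le\log4$. Let $H$ be the tangent space to a fibre of $T\to X$. Since $\Theta$ involves only the differentials $\dd x$, the form $\dd\Theta$ vanishes on pairs of vectors in $H$. At a point $(u,\omega)$, the image of $H$ under contraction with $\dd\Theta$ is spanned by the two self-dual forms orthogonal to $\omega$, together with:
\[
\omega(S\,\cdot,\cdot)+\omega(\cdot,S\,\cdot),\qquad S=\tfrac12g_u^{-1}\partial_ug_u\ge\tfrac12.
\]
This last form is a positive $(1,1)$-form for the complex structure defined by $(g_u,\omega)$. It is therefore orthogonal to the other two and has positive square. So $\dd\Theta$ is adapted to $H$. Deforming $S$ to $\frac12\mathrm{Id}$ shows that the orientation of $H$ in Lemma \ref{adiabatic} is given by $\dd u\w v$. In bounded local coordinates, the forms $\bar r^{-1}\dd\Theta$ range over a compact set of adapted forms.

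Put $\mu=\bar r^{-1}\dd P\w v$, so that $|\mu|=O(\delta/\bar r)$. Where $h_0=h_1$ or $\chi_1'=0$, one has $\partial_u\varrho\ge\varrho$ and hence $\partial_uP\ge\varrho^3$. Elsewhere, the last term of $P$ contributes at least a fixed multiple of $\delta^{1.01}$ to $\partial_uP$, while the first contributes $O(\bar r^3)$. In both cases $\mu(H)\ge c\,\bar r^2$ for a fixed $c>0$. Thus:
\[
|\mu|^2/\mu(H)=O(\delta^2/\bar r^4)\to0,
\]
and Lemma \ref{adiabatic} applies.

Complete $\{u\ge0\}\subset T$ by the part $\{|t|\le r_0\}$ of the given slot, and map the result to $\Lambda^+_{h_1}$ by taking self-dual parts. On each fibre this is a local diffeomorphism of $\R^3$, because a positive 3-plane is transverse to $\Lambda^-_{h_1}$. It is the identity outside a compact set, and hence is a diffeomorphism. This gives the required slot. Where the two sets of data agree, $\varrho=|t|$ and nothing has changed.
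\end{proof}

\begin{Rk}\label{hollow}
The new slot contains an isomorphic copy of a neighbourhood of the old inner part. Elsewhere, it is given by formulae which do not involve the form on that part. A slot may therefore be left undefined on a subset of its inner part, called its \emph{hollow}.

Along each path of slots constructed below, a neighbourhood of the hollow moves by an isotopy which preserves the form. Extend this to an ambient isotopy by cutting off its velocity field, and pull back. The path then differs from its initial form by closed forms which vanish near the hollow. Such a deformation can be performed inside a manifold whatever the hollow contains. This pull-back is understood whenever slots are inserted into $M$.
\end{Rk}

\subsection{Moving and stretching}\label{moving}

For $\Lambda\ge0$, put $X_\Lambda=[0,\Lambda+6]\times\{|x'|\le2\}$ and let $f_\Lambda$ be the distance from the ray $(-\infty,\Lambda+3]\times\{0\}$. Fix smooth functions $m_-:\R\to[-2,0]$ and $m_+:\R\to[0,1]$ such that:
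\[
m_-=-2\text{ on }[0,\tfrac14],\quad m_-=0\text{ on }[\tfrac12,\infty),\quad m_+=1\text{ on }[0,\tfrac34],\quad m_+=0\text{ on }[1,\infty).
\]
A \emph{finger} of length $\Lambda$ and \emph{excess} $\varepsilon\in[0,\frac12]$ is a slot over $X_\Lambda$ for the Euclidean metric, with constant thickness, base $\{f_\Lambda\le1\}$ and profile $m_-(f_\Lambda)+\varepsilon m_+(f_\Lambda)$. It extends by $\phi_0$ to a slot over the half-space $\{x_0\ge0\}$.

Take a finger with thickness $r$ and profile $m$. Let $\Phi_s$ be a bounded isotopy of the inclusion of $\{f_\Lambda\le2\}$ into the half-space, stationary on $\{x_0\le1\}$. Let $\zeta$ be a bounded cut-off which vanishes near $x_0=0$, is supported in $\{f_\Lambda\le\frac32\}$ and equals $1$ on $\{x_0\ge1,\ f_\Lambda\le\frac54\}$. First use Lemma \ref{compare}, with unchanged metric, to raise the profile linearly to $m+\delta^{0.01}\zeta$. Then, for each $s$, push the original finger forward by $\Phi_s$ and apply Lemma \ref{compare}, with $h_1$ Euclidean and $m_1=(\Phi_s)_*(m+\delta^{0.01}\zeta)$. The result is a path of Euclidean slots which starts at the finger and is constant near $x_0=0$. Call this \emph{moving the finger by $\Phi$}.

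Suppose that, on a fixed neighbourhood of some similar copy of $X_{\Lambda'}$:
\begin{equation}\label{standard}
\Phi_1\{f_\Lambda\le\tfrac14\}\supset\{f_{\Lambda'}\le\tfrac12\},\qquad
\Phi_1\{f_\Lambda\le\tfrac32\}\subset\{f_{\Lambda'}\le\tfrac34\},\qquad
|\dd\Phi_1^{-1}|\le D.
\end{equation}
There, the final profile is at most $m_-(f_{\Lambda'})+(\varepsilon+\delta^{0.01})m_+(f_{\Lambda'})$, and the thickness may be taken to be $4D^2r$. Raise the profile once more. Over this copy, the slot then has the base and profile of a finger of excess $\varepsilon+\delta^{0.01}$, and its thickness is $16D^2r$.

\begin{Lem}\label{stretch}
Take a finger of length $0$, thickness $\delta^{0.39}$ and excess at most $\frac13$, and let $1\ll\Lambda\le\delta^{-2}$. There is a path of Euclidean slots over $X_\Lambda$ which starts at this finger, is constant near $x_0=0$, and has the following properties.
\begin{enumerate}
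\item The thickness is $\delta^{0.37}$, and the profiles are bounded with values in $[-2,\frac12]$.
\item The base at time $s$ lies in $\{f_{\Lambda(s)}\le\frac32\}$, where $\Lambda(s)$ increases continuously from $0$ to $\Lambda$.
\item The final profile is at most $-\frac32$ on $\{f_\Lambda\le\frac14\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix a large constant $N$. Given a finger of length $\Lambda_1$, stretch the interval $1\le x_0\le\Lambda_1+2$ by a factor of at most $N$, translating the part beyond it. Follow this by a fixed reparametrisation of the distance from the axis, switched on over $1\le x_0\le\frac32$. This arranges \eqref{standard} on $\{x_0\ge2\}$. The isotopy is bounded in terms of $N$ alone. The constant $D$ is independent of $N$, because the inverse of a stretch is contracting. The part of the resulting slot over $\{x_0\ge2\}$ is again a finger, so the operation can be repeated on that part.

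The total length $\Lambda$ is reached after $O(1+|\log\delta|/\log N)$ operations. Each multiplies the thickness by $16D^2$ and adds $\delta^{0.01}$ to the excess. For $N$ large, the total factor is at most $\delta^{-0.01}$ and the total addition tends to $0$. The bounds do not deteriorate, since each operation starts from a finger and the part left behind is never altered again.
\end{proof}

\section{The overtwisted model}\label{overtwisted}

Fix a smooth function $\chi$ which equals $1$ on $[0,1]$, has negative derivative on $(1,5)$ and vanishes on $[5,\infty)$. Fix a unit vector $t_*\in\R^3$ and a small constant $\delta_0>0$. Let $f$ be the distance in $\R^4$ from $[97,103]\times\{0\}$, and let $v$ be the solid angle form about $t_*$. Define:
\begin{equation}\label{model}
\ot=\phi_0-\delta_0\,\dd\Big(m_-(f)\,\chi\big(\delta_0^{-0.3}|t-t_*|\big)\Big)\w v,\qquad K=\{f<1,\ |t-t_*|<\delta_0^{0.4}\}.
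\end{equation}
Near $\R^7\setminus K$, this is a smooth closed form which differs from $\phi_0$ by $O(\delta_0^{0.1})$. It is therefore of $\G$-type, and it extends over $K$ as a non-closed $\G$ 3-form close to $\phi_0$. Over $\{x_0\ge100\}$ and near $t=t_*$, it is a finger with parameter $\delta_0$, length $0$ and excess $0$, whose hollow lies in $K$.

Fix $\ell>1$ and let $C$ be the cone $\{x_0>0,\ |t|\le x_0,\ |x'|\le4x_0\}$. Take $\delta_0$ small in terms of $\ell$. In particular, the images of the slab $\{|t-t_*|\le5\delta_0^{0.3}\}$ under the dilations $\ell^k$, $k\in\Z$, should be disjoint. Let $K^+$ be the union of $K$ and a thin open tunnel which joins $K$ to $\partial C$ inside the part of the slab where $x_0<99$. Make the dilated copy of the modification \eqref{model} in each slab. This gives a closed $\G$ 3-form, still written $\ot$, on:
\[
\widetilde O=C\setminus\bigcup_k\ell^kK^+.
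\]
Dilation by $\ell$ multiplies it by $\ell^3$. It therefore descends to $O=\widetilde O/\ell^\Z$, as a form with values in a flat line bundle. The space $O$ is compact and is homotopy equivalent to $C/\ell^\Z\cong S^1\times D^6$.

\begin{Defn}
An extension problem is \emph{overtwisted} if $M$ contains a closed embedded copy of $O$, or of $\widetilde O\cap\{x_0\le1\}$, near which $F_z=a_z=\ot$ for all $z$.
\end{Defn}

Nothing is assumed about the forms inside $K$. The results of the introduction will be deduced from the following theorem.

\begin{Thm}\label{tech}
Every overtwisted extension problem has a solution.
\end{Thm}

The first task is to produce fingers with arbitrarily small parameter at fixed places.

\begin{Prop}\label{supply}
Let an overtwisted problem and an integer $n_0$ be given. There is a closed subset $\mathcal W$ of the model, with $M\setminus\mathcal W$ connected, which has the following properties.
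\begin{enumerate}
\item $\mathcal W$ contains $n_0$ disjoint copies of $X_0$ in $\{t=0\}$. Each can be prolonged within $\{t=0\}$, across its face $x_0=6$, into $M\setminus\mathcal W$.
\item For a sequence $\delta\to0$, there are exact, compactly supported deformations of $\ot$ through $\G$ 3-forms. They take place in the model, within distance $o(1)$ of $\mathcal W$. On a fixed tube around each copy, translated in $t$ by $o(1)$, the final form is a finger of length $0$, thickness $\delta^{0.39}$ and excess at most $\frac13$, continued outwards by:
\[
\phi_0-\delta\,\dd\big(m\,\chi(|t|/b_0)\big)\w v,\qquad b_0=\delta_0^{-1/30}\delta^{1/3}.
\]
\end{enumerate}
\end{Prop}

\begin{proof}
Work first in the slab about $t_*$, over the sector $\Sigma=\{x_0\ge100,\ |x'|\le x_0\}$, and place $X_0$ at $(100,0)$. Continue every slot outwards as in eqn.\ \eqref{model}, with its own profile in place of $m_-(f)$.

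Let $W$ be a large power of $\ell$. Move the finger within $\Sigma$ until its tip lies in the dilate $WX_0$ and its base meets $\{x_0\ge100W\}$ only there. Enlarge the tip on the way, so that \eqref{standard} holds on $WX_0$ with $D=D_0/W$ for an absolute constant $D_0$.

Now rescale $\R^7$ by $W^{-1}$ and the form by $W^{-3}$. A finger with parameter $\delta$ and thickness $\delta^{0.4}$ has become a finger with parameter $\delta/W^3$ and thickness:
\[
16D_0^2\,\delta^{0.4}/W^3\le(\delta/W^3)^{0.4},
\]
provided that $W$ is large. The same move can therefore be repeated indefinitely, if $\delta_0$ is small in terms of $W$. After $k$ moves the parameter is $\delta=\delta_0W^{-3k}$ and the excess is at most $\sum_i(\delta_0W^{-3i})^{0.01}\le\frac14$. In the rescaled coordinates, the slot is centred on $t=t_*/W^k$ and the cut-off radius is $b_0$. The outward continuation stays $C^0$-close to $\phi_0$ throughout.

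Attach $n_0$ disjoint straight cylinders to the side of $\Sigma$, inside $C$, each ending in a copy of $X_0$ outside $\Sigma$. Place them so far out that they lie in one fundamental domain for the dilations. Move the finger once more, by a fixed isotopy which pushes its base into all these cylinders and achieves \eqref{standard} on each copy. For large $k$, this gives the required fingers.

Each move is supported in a 7-ball, and so changes the form by the differential of a compactly supported form. Since the dilates of the slab are disjoint, the whole deformation descends to $O$. In the case of $\widetilde O\cap\{x_0\le1\}$, dilate it so that it starts at a very small copy of $K$ and ends at a fixed scale inside $\{x_0<\frac12\}$.

Take $\mathcal W$ to be the closure of the union of the dilates of $(\text{slab}\times\Sigma)\setminus K$, together with the $n_0$ cylinders in $\{t=0\}$; in the second case, truncate it at $x_0=\frac12$. Its complement is connected. Indeed, each copy of $K$ is reached through its tunnel, and any other point can be moved out of the sector in the $x'$-directions, after a small perturbation to avoid the cylinders.
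\end{proof}

\section{Theorem \ref{tech}: removing the defects}\label{removing}

Apply Proposition \ref{reduce}, taking $E$ to be the model, to obtain a family $\phi$ with fibred defects. The construction is described for one defect $(Z,U)$. It is carried out for all defects simultaneously, with the same $\delta$, which is chosen last.

\subsection{Choosing the constants}

Let $v_0$ be the solid angle form on $\R^3\setminus0$, and define $\varpi\ge0$ by $\dd\big(\chi(|t|)\big)\w v_0=-\varpi\,\dd t^{123}$. There are constants $c_1,C_1>0$ such that the translates of $\varpi$ by a coset of $\Z^3$ sum to at least $c_1$, while its translates by any $\frac12$-separated set sum to at most $C_1$. Choose $\varsigma>0$, and then an integer $n$, such that:
\begin{equation}\label{room}
\phi_z-\lambda\,\dd t^{123}\text{ is of $\G$-type }
\begin{cases}
\text{on }(Z\times U)\setminus(Z^\circ\times U^\circ)&\text{for }\lambda\ge-6\varsigma C_1,\\
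\text{on }Z\times U&\text{for }\lambda\ge n\varsigma c_1.
\end{cases}
\end{equation}
Put $b=(\delta/\varsigma)^{1/3}$.

Apply Proposition \ref{supply} so that each defect has its own $n$ fingers. Perform that deformation fully for $z$ in the parameter cubes, and switch it off towards $\partial D^q$.

\subsection{Constructing coassociative cylinders}

The base $X_0$ of the $k$th finger, $1\le k\le n$, will now be prolonged to a long embedded cylinder which winds through $U$.

Choose an embedding $e$ of $\R/\Z\times\{|y'|\le3\}$ into the interior of the 4-ball, preserving the coassociative orientation, and put $e_k(y_0,y')=e(y_0,16^{-k}y')$. The shells $e_k\{\frac14\le|y'|\le2\}$ are then pairwise disjoint. Arrange that:
\begin{itemize}
\item every core $e_k\{|y'|\le\frac14\}$ contains the ball $\{|x|\le\frac14\}$;
\item for $\frac12\le y_0\le1$, $e(y)=(y_0/10,\,\eta y')+\mathrm{const}$, where $\eta>0$ is small in terms of $n$.
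\end{itemize}

Let $\tau_k(y_0)$, $y_0\ge0$, traverse an injective path along the edges of the lattice $\Z^3+\frac kn(1,1,1)$. It crosses one edge while $y_0\in[0.6,0.9]+i$, for each integer $i$, and is otherwise stationary. Require that $b\tau_k$ stay in $\{|t|<0.9\}$ and visit every lattice point in $[-0.3,0.3]^3$. Require also that it start and end within $O(b)$ of two fixed points with $|t|>0.6$, these $2n$ points being distinct. Consider the helicoid:
\[
y\mapsto\big(b\tau_k(y_0),e_k(y)\big)\in U.
\]
It has $O(b^{-3})$ turns. Prolong it backwards within the fibre $t=b\tau_k(0)$ to the boundary of $U$, by a fixed embedded cylinder which avoids $e_k\{0<y_0\le0.8\}$. Call this the \emph{entry}. Over any point $x$, all the sheets of all $n$ helicoids are at least $cb$ apart, where $c>0$ depends only on $n$.

Join the end of each finger to the corresponding entry by an arc. Choose all these arcs disjoint from each other, from $\mathcal W$ and from the boxes $U_i$ with $Z_i\cap Z\ne\emptyset$. This is possible because $M\setminus\mathcal W$ is connected and those boxes are disjoint balls. The arcs may pass through $K$. Along them, $\phi_z$ is of $\G$-type for all $z\in Z$.

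Since $\mathrm{SU}(3)$ is connected and $Z$ is contractible, (G2) provides framed coassociative planes tangent to each arc, depending on $z\in Z$ and matching the given ones at both ends. Use them to thicken the arc to a cylinder of small fixed width $\eta'$, which widens near its ends inside the given coassociative submanifolds. The $o(1)$ translations of the two ends are absorbed by $o(1)$ changes of this cylinder. The result is an embedding $\iota_k$ of $X_\Lambda$, where $\Lambda=O(\delta^{-1})$. It is defined on a slightly larger cylinder, which leaves room for cut-offs.

The form $\iota_k^*\phi_z$ is non-zero only in two kinds of place, and it can be removed in both.
\begin{itemize}
\item Along the arc it is $O(\eta')$. Its primitive by radial homotopy to the axis is $O(\eta'^2)$. Extend this primitive, cut it off at distance comparable to $\eta'$ and subtract its differential. This changes $\phi_z$ by $O(\eta')$.
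\item Where $\tau_k$ is moving it is $O(b)$, in the coordinates $x$. The radial primitive is $O(b\eta)$. Extend it independently of $t$ and cut it off at distance $cb/3$ from the sheet. Subtracting its differential changes $\phi_z$ by $O(\eta/c)+O(b)$.
\end{itemize}
Make these changes for $z$ in a cube $Z'$ with $Z^\circ\Subset Z'\Subset Z$, and switch them off towards $\partial Z$. They are as small in $C^0$ as desired. Continue to write $\phi$ for the resulting family. The cylinders are now coassociative for $z\in Z'$.

\subsection{Releasing the flux}

Lemma \ref{stretch} gives a path of Euclidean slots over each cylinder. As $z$ moves inwards from $\partial Z'$ to $Z^\circ$, run through these $n$ paths one after another. Thus at most one path is incomplete at a time, and all are complete on $Z^\circ$.

Let $m_k$ be the current profile plus $\delta^{0.01}\zeta$, where $\zeta$ is a bounded cut-off which equals $1$ on $\{x_0\ge6,\ f_{\Lambda(s)}\le1.6\}$ and is supported in $\{x_0\ge5,\ f_{\Lambda(s)}\le1.8\}$. At the start of the path, $m_k$ is the profile $m_k^0$ of the finger.

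Extend $\iota_k$ to an immersion $j_k$ of $X_\Lambda\times\{|t|\le O(b)\}$, using a bounded, positively oriented normal frame. Over $X_0$ and inside $U$, let it be given by translation in $t$. Away from the cylinders, define the closed form:
\begin{equation}\label{flat}
\phi^\flat=\phi-\delta\sum_k(j_k)_*\,\dd\Big((m_k-m_k^0)\,\chi\big(|t|/(Rb)\big)\,v_0\Big),
\end{equation}
where $(j_k)_*$ sums over sheets. Here $R\ge1$ is a bounded function which equals $1$ on the helicoid, increases along the entry and is a large constant outside $U$.

Consider the region at distance at least a fixed multiple of $r_*$ from the cylinders. The terms in eqn.\ \eqref{flat} which involve $\dd m_k$, $\dd m^0_k$ or $\dd R$ are $O(\delta/r_*^2)=o(1)$ there. Outside $U$, it follows that $\phi^\flat=\phi+O(R^{-3})+o(1)$, which is of $\G$-type. Inside $U$:
\[
\phi^\flat=\phi-\lambda\,\dd t^{123}+o(1),\qquad
\lambda=-\varsigma\sum_{\text{sheets}}m_k\,R^{-3}\,\varpi\Big(\frac{t-b\tau_k}{Rb}\Big),
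\]
and $|\lambda|$ is bounded in terms of $n$ and $\varsigma$.

A completed helicoid has $m_k\le-1$ on its core, except near its tip. At a given point, negative contributions to $\lambda$ can therefore come from at most three helicoids: one whose shell contains $x$, one whose entry or tip is near $t$, and one which is incomplete. Hence $\lambda\ge-6\varsigma C_1$ everywhere. On $Z^\circ\times U^\circ$, each helicoid contributes at least $\varsigma c_1$, so $\lambda\ge n\varsigma c_1$. By \eqref{room}, $\phi^\flat$ is of $\G$-type in the region considered, provided that $\eta$ and $\delta$ are small.

\subsection{Inserting the slots}

Near the $k$th cylinder, and outside the inner part of the original finger, write:
\[
\phi^\flat=\psi-\delta\,\dd m_k\w v_0.
\]
The form $\psi$ is closed, extends smoothly across the cylinder and equals $\phi_0$ over $X_0$. By the estimates above, it takes values in a fixed compact set of $\G$ 3-forms. Its derivatives along the cylinder are bounded, and its first normal derivatives are $O(b^{-1})$.

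Moreover, the cylinder is coassociative for $\psi$. Indeed, the displacement in $t$ between two sheets depends on at most one variable. The 2-form in eqn.\ \eqref{flat} which belongs to one sheet therefore pulls back to zero on any other sheet.

Let $h$ be the metric induced by $\psi$ on the cylinder. It is bounded, and it is Euclidean on $X_0$. Reparametrise the tube by $\Lambda^+_h$ as in \S\ref{tubes}, using a change of coordinates which is linear in $t$. Three estimates then hold.
\begin{itemize}
\item By radial homotopy, $\psi=\phi_h+\dd\gamma_1$, where $\gamma_1=O(|t|^2/b)$ and $\dd\gamma_1=O(|t|/b)$.
\item The forms $v_0$ and $v$ are Euler forms of the same sphere bundle, for two bounded metrics and connections. By transgression, $v_0=v+\dd\xi$, where $\xi=O(|t|^{-1})$.
\item The reparametrisation changes the function $m_k$ by $O(|t|)$.
\end{itemize}
Consequently, on $\{r_*\le|t|\le4r_*\}$:
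\[
\phi^\flat=\phi_h-\delta\,\dd m_k\w v+\dd\gamma,\qquad
\gamma=O\big(r_*^2/b+\delta/r_*\big)=o(r_*),\qquad \dd\gamma=o(1).
\]
Here $\gamma=0$ over $X_0$, and $\gamma=\gamma_1$ away from $\supp m_k$.

Subtract $\dd(\zeta'\gamma)$ from $\phi^\flat$, where the cut-off $\zeta'$ equals $1$ on $\{|t|\le2r_*,\ f_{\Lambda(s)}\le1.9\}$ and is supported in $\{|t|\le3r_*,\ f_{\Lambda(s)}\le2\}$. This is an $o(1)$ change. Next apply Lemma \ref{compare} to the current Euclidean slot, with $h_1=h$, with $m_1=m_k$ and with $r_1$ a fixed multiple of $\delta^{0.37}$. The resulting slot agrees with the modified $\phi^\flat$ around the boundary of $\{|t|\le r_*,\ f_{\Lambda(s)}\le1.85\}$, and with the original finger near $x_0=0$. Insert it there.

This produces a family of closed $\G$ 3-forms, continuous in $z$. Nothing has been changed along a cylinder whose path has not yet started. If a cylinder enters $K$, then $j_k$ may meet the image of its own hollow, or of the hollow of another finger. This causes no difficulty, since by Remark \ref{hollow} the change made on each tube vanishes near its hollow.

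The total change in this subsection and the last is a sum of push-forwards, by the maps $j_k$, of closed 3-forms compactly supported in 7-balls. These have compactly supported primitives, which can be chosen to depend linearly on them. All earlier changes were exact, so the family has the form $a+\dd\beta$ with $\beta$ compactly supported.

\subsection{The homotopy class}

The same construction can be applied to the non-closed forms $\phi-s\lambda'\,\dd t^{123}$, $0\le s\le1$, where $\lambda'$ is the function defining the regularisation. The cylinders remain coassociative, because $t$ has rank at most $1$ on them. In the gluing step, interpolate linearly between the two 3-forms in place of cutting off $\gamma$. For $s=0$, the two gluings differ by $o(1)$ and so are homotopic.

First let $s$ increase from $0$ to $1$. When $s=1$, with $\lambda'$ large enough, the bound $\lambda\ge-6\varsigma C_1$ suffices on all of $Z\times U$. The $n$ paths of slots can therefore be retracted, one after another, through $\G$ 3-forms. Finally, undo the small perturbations along the cylinders and the deformation of Proposition \ref{supply}. This ends at the regularisation of the original family, which is homotopic to $F$. The proof of Theorem \ref{tech} is complete.\qed

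\section{Deducing the main theorems}

\begin{proof}[Proof of Theorem \ref{lcc}]
Let $L$ be the trivial line bundle with flat connection $\dd-\theta$. Since $\theta$ is not exact, some embedded loop has holonomy $\ell^3>1$. Identify a neighbourhood of this loop with $C/\ell^\Z$, compatibly with the orientations and the flat line bundles.

The space of $\G$ 3-forms on $\R^7$ is homotopy equivalent to $\R\mathrm P^7$. There are therefore two homotopy classes of $\G$ 3-forms on this neighbourhood, and changing the framing of the loop interchanges them. Hence, for a suitable framing, the given form is homotopic to a form $F$ which equals $\ot$ near $O$. Since $H^3(O;L)=0$, the prescribed class has a representative $a$ which also equals $\ot$ near $O$. Now apply Theorem \ref{tech} with $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\ell=2$. Self-similar forms are the same as forms on $(\R^7\setminus0)/2^\Z$ with values in the flat line bundle of holonomy $8$. This manifold contains $O$ and its disjoint image $O'$ under $(t,x)\mapsto(t,-x)$, a map which preserves $\phi_0$. Choose a $\G$ 3-form $F$ close to $\phi_0$ and a closed form $a$, both equal to the model near $O\cup O'$. The complement of $O'$ is connected, because of the tunnel. Apply Theorem \ref{tech} on this complement, and let $\phi_*$ be the lift of the resulting form to $\R^7\setminus0$. It is closed, self-similar and homotopic to $\phi_0$. Up to a constant factor, every punctured neighbourhood of the origin contains a copy of $\widetilde O\cap\{x_0\le1\}$.

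Now let $F:D^q\to\Omega^3_*(M;\phi_A)$ send $\partial D^q$ into $\CL^3_*(\alpha;\phi_A)$. After reparametrising, it does so on a collar of $\partial D^q$. The closed 3-forms on $M\setminus p$ which represent $\alpha$ and have the prescribed germs form an affine space. This space is non-empty, by the hypothesis on $\phi_A$ and because a punctured ball has $H^3=0$. Hence there is a family $a$ in this space which agrees with $F$ near $\partial D^q$.

The pair $(a,F)$ is an overtwisted extension problem on the connected manifold $M\setminus(A\cup p)$. By Theorem \ref{tech}, $F$ is homotopic relative to $\partial D^q$ to a map into $\CL^3_*(\alpha;\phi_A)$. The same argument applies with $\CL^3_*(M;\phi_A)$ in place of $\CL^3_*(\alpha;\phi_A)$. Both spaces therefore include into $\Omega^3_*(M;\phi_A)$ by weak homotopy equivalences, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
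The space $\Omega^3_*(M)$ is non-empty, because $M$ is spin and $\phi_*$ is homotopic to $\phi_0$. Hence there is a form $\phi\in\CL^3_*(0)$. Let $a$ be a representative of $\alpha$ which vanishes near $p$. For large $k$, the form $8^k\phi+a$ is of $\G$-type, and its volume tends to infinity with $k$. Pulling it back by a diffeomorphism isotopic to the identity, equal to dilation by $2^{-k}$ near $p$, gives an element of $\CL^3_*(\alpha)$.

Finally, pull back such an element by a smooth homeomorphism of $M$ which is homotopic to the identity, is a diffeomorphism away from $p$, and equals $y\mapsto e^{-1/|y|^2}y$ near $p$. The derivatives of $\phi_*$ of order $i$ are $O(|y|^{-i})$. The pull-back therefore extends smoothly over $p$, where it vanishes to infinite order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Here $\ot$ is the form \eqref{model}, with $\delta_0$ chosen for $\ell=2$. It has a $\G$ extension over $K$. It also has a closed extension, since $H^3(\R^7\setminus K)=0$. Applying (2) on $K$ gives (1).

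Conversely, assume (1), and let $(a,F)$ be as in (2). After a homotopy of $F$ and an exact change of $a$, both equal $\phi_0$ on some coordinate ball. Apply Proposition \ref{reduce} away from this ball. For each $\delta$, the proof of Proposition \ref{supply} uses just one small dilate of $\ot$ in a flat background. By (1), this dilate can be inserted into the ball as a closed $\G$ 3-form, by an exact, compactly supported change. The argument of \S\ref{removing} then removes the defects.

The insertion may alter the homotopy class, but only by an element of $\pi_7(\R\mathrm P^7)$ which is independent of $\delta$. Altering $F$ beforehand by the inverse element, in another ball, compensates for this. This proves (2).
\end{proof}

\end{document}
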